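\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}

\title{Cubic Poisson algebras for missing label problems and
irrational spectra of the labelling operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The scalars which supply the missing label in the reductions
$SU(3)\supset SO(3)$ and $SU(3)\times SU(3)\supset SU(3)$ close in a
cubic algebra. It is shown that no Hermitian element of this algebra,
of any order, has a rational spectrum, apart from the polynomials in
the Casimir operators. This answers a question going back to Racah.
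For operators with algebraic coefficients the rational eigenvalues
have density zero. Rational eigenvalues would make the operator, to
leading order, a polynomial in number operators, as in a deformed
oscillator realization. The Casimir relation would then produce a
period of an abelian integral of the first kind equal to a nonzero
algebraic multiple of $\pi$, which is impossible. The result is
extended to the Clebsch--Gordan problem of every compact simple group
not of type $A_1$, $B_2$ or $G_2$, and to $SU(q)\supset SO(q)$ for
$q\ge5$.
\end{abstract}

\section{Introduction}\label{sec:Intro}

When a representation of a compact group $G$ is restricted to a
subgroup $H$, a representation of $H$ may occur several times. The
Casimir operators do not distinguish the copies, and one speaks of a
missing label. The two most familiar instances are the chain
$SU(3)\supset SO(3)$ of the nuclear shell model \cite{Elliott} and the
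product of two representations of $SU(3)$. An orthonormal basis is
obtained by diagonalizing an additional Hermitian operator, which is a
polynomial in the generators of $G$ and commutes with $H$.

For the coupling of three angular momenta, and for the
Gelfand--Tsetlin chains, the additional operators have rational
eigenvalues given by simple formulae. For $SU(3)\supset SO(3)$ the
lowest operators, of orders three and four, have irrational
eigenvalues \cite{BM,JMPW}. The question whether a better choice
exists goes back to Racah \cite{Racah}; see \cite{JMPW,MPSW} for the
subsequent work. A negative answer has long been expected, but we know
of no proof for operators of arbitrary order. No finite calculation
can provide one, since by the density theorem a scalar of high order
can be given any prescribed integer eigenvalues on finitely many
multiplicity spaces.

The closest earlier results describe the algebra of all scalars. Its
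generators for $SU(3)\supset SO(3)$ were found by Judd, Miller, Patera
and Winternitz \cite{JMPW}, and it is studied as a polynomial algebra
in \cite{CLMZ}. For the product of two representations of $SU(3)$,
Cramp\'e, Poulain d'Andecy and Vinet obtained its presentation and its
$E_6$ symmetry \cite{CPV1}, and represented the lowest labelling
operators by tridiagonal matrices \cite{CPV2}.

Algebras of a similar form are generated by the integrals of two
dimensional superintegrable systems. Daskaloyannis \cite{Das} wrote
their classical version in terms of one Casimir relation
$C^2=2h(A,B)+\mathrm{const}$. In the quadratic case he realized the
quantum algebra by a deformed oscillator, with $A$ a polynomial in the
number operator, and so obtained the finite dimensional
representations from algebraic equations.

In this paper a similar polynomial dependence appears as a necessary condition. We
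show that a labelling operator with rational eigenvalues must be, to
leading order, a rational polynomial in number operators, and that the
Casimir relation of the missing label algebra does not allow this. The
conclusion is that \emph{in both chains a Hermitian scalar with
rational spectrum is a polynomial in the Casimir operators, and so
labels nothing}. Two deep results are quoted: the Bohr--Sommerfeld
rule to all orders and W\"ustholz's analytic subgroup theorem.

The plan is the following. Section \ref{sec:Poisson} treats a class of
cubic Poisson algebras and the periods of their Hamiltonian flows. In
section \ref{sec:Chains} the two missing label problems are shown to
belong to this class. The operator algebra is introduced in section
\ref{sec:Assoc} and the number operators in section \ref{sec:Number}.
The main theorems are proved in section \ref{sec:Rep}, and are applied
to groups of higher rank in section \ref{sec:Higher}. Section
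\ref{sec:Discussion} contains a discussion and some open problems.

\section{Cubic Poisson Algebras}\label{sec:Poisson}

Following \cite{Das}, consider the brackets
\begin{equation}\label{eq:alg}
\{A,B\}=C,\qquad \{A,C\}=\partial h/\partial B,\qquad
\{B,C\}=-\partial h/\partial A
\end{equation}
on the complex surface $S$ defined by the Casimir relation
$C^2=2h(A,B)$. Give $A,B,C$ the weights $3,4,6$. We assume that
\begin{equation}\label{eq:h}
2h(A,B)=\alpha B^3+\beta A^4+(\text{terms of weight}<12),
\qquad\alpha\beta\ne0 .
\end{equation}
The polynomial $h$ is irreducible, because its top part is. Hence $S$
is irreducible and has finitely many singular points. On the smooth
part, the bracket is inverse to the nowhere vanishing form
\[
\omega=\frac{dA\wedge dB}{C}.
\]

Let $y=a(A,B)+C\,b(A,B)$ be a nonconstant polynomial on $S$. For all
but finitely many $E$, the curve $\Gamma_E=\{y=E\}$ avoids the
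singular points of $S$ and the critical points of $y$. The Hamiltonian
vector field of $y$ is then tangent to $\Gamma_E$ and has no zeros on
it. We denote by $\eta$ the one-form on $\Gamma_E$ taking the value
$1$ on this field. Thus $\eta=\pm\omega/dy$ is the differential of the
time.

\begin{lemma}\label{lem:first}
For all but finitely many $E$, the form $\eta$ extends holomorphically
to the smooth completion of $\Gamma_E$.
\end{lemma}

\begin{proof}
We first show that for each $R$ the integral of $|\omega|^2$ over the
part of $\{|y|\le R\}$ outside a large compact set is finite. The
complement of a large compact set in $S$ is covered by the following
two charts, with $|u|\le1$ and $t\ne0$ small:
\[
\begin{array}{llll}
A=t^{-3},& B=u\,t^{-4},& C=v\,t^{-6},& v^2=\alpha u^3+\beta+O(t),\\
A=u\,t^{-3},& B=t^{-4},& C=v\,t^{-6},& v^2=\alpha+\beta u^4+O(t).
\end{array}
\]
The terms $O(t)$ are polynomials in $u,t$. At $t=0$ each equation
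defines a smooth irreducible curve. Near any point of this curve we
have local coordinates $(w,t)$, with $w$ a translate of $u$ or $v$,
and
\[
\omega=\mathrm{const}\cdot t^{-2}\,\frac{dt\wedge du}{v}
=(\text{unit})\cdot t^{-2}\,dt\wedge dw .
\]

Let $m>0$ be the weight of $y$. Then $y=t^{-m}g(w,t)$ with $g$
holomorphic. The function $g(\cdot,0)$ is the restriction to the curve
$t=0$ of the top part of $y$. It is not identically zero, because $v$
is not a rational function of $u$.

We bound its zeros by counting its poles. In the first chart the curve
has one point at infinity, where $u$ and $v$ have poles of orders $2$
and $3$. So $g(\cdot,0)$ has at most $m/2$ poles. In the second chart
there are two points at infinity, at each of which the orders are $1$
and $2$. So there are at most $2m/3$ poles. In both charts every zero
therefore has order $\nu\le2m/3$.

Near a point where $g\ne0$ the set $\{|y|\le R\}$ is empty for small
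$t$. Near a zero of order $\nu$, the Weierstrass preparation theorem
writes $g$ as a unit times a monic polynomial of degree $\nu$ in $w$.
For fixed $t$, the inequality $|y|\le R$ confines $w$ to $\nu$ discs
of radius $O(|t|^{m/\nu})$. The integral of $|\omega|^2$ is thus
bounded by a multiple of
\[
\int_{|t|<1}|t|^{2m/\nu-4}\,d^2t\le\int_{|t|<1}|t|^{-1}\,d^2t<\infty .
\]
Finitely many such neighbourhoods suffice, which proves the claim.

Now take a smooth projective surface $\bar S$, containing the smooth
part of $S$ and mapping onto the projective closure of $S$, on which
$y$ extends to a morphism to $\mathbb P^1$. A boundary curve on which
$y$ is not constant lies at infinity. If $\omega$ had a pole along it,
$|\omega|^2$ would not be integrable near a general point of that
curve, where $y$ is bounded. Hence the poles of $\omega$ lie in
finitely many fibres of $y$. On any other smooth fibre, $\omega/dy$ is
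holomorphic.
\end{proof}

The finitely many values of $E$ excluded so far will be called
exceptional. The behaviour of the time form at infinity was used in a
related way, for isochronous systems in the plane, by Gavrilov
\cite{Gavrilov}.

We need the following form of the analytic subgroup theorem
\cite{Wust,HW}. \emph{Let $\mathcal G$ be a connected commutative
algebraic group over $\Qb$, and let
$u\in\operatorname{Lie}\mathcal G(\C)$ satisfy
$\exp u\in\mathcal G(\Qb)$. Then the smallest subspace defined over
$\Qb$ which contains $u$ is the Lie algebra of a connected algebraic
subgroup.} The next lemma is a standard consequence, due to Schneider
in genus one.

\begin{lemma}\label{lem:period}
Let $h$ and $y$ have algebraic coefficients, and let $E$ be algebraic
and not exceptional. For a closed path $\gamma$ in $\Gamma_E$, the
period $\oint_\gamma\eta$ is not a nonzero algebraic multiple of
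$\pi$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of the completed component of $\Gamma_E$
containing $\gamma$. By Lemma \ref{lem:first}, $\eta$ is a linear form
on $\operatorname{Lie}J$ defined over $\Qb$. The path gives a vector
$u_\gamma$ with $\exp u_\gamma=0$ and
$\eta(u_\gamma)=\oint_\gamma\eta$.

Suppose that this number is $2\pi i\,\kappa$, with
$\kappa\in\Qb\setminus\{0\}$. Then $u=(u_\gamma,2\pi i)$ lies in the
hyperplane $\eta(z)=\kappa z_0$ of the Lie algebra of
$J\times\mathbb G_m$. So this hyperplane contains the Lie algebra of a
connected algebraic subgroup $\mathcal G'$, with
$u\in\operatorname{Lie}\mathcal G'(\C)$. Either $\mathcal G'$ contains
the factor $\mathbb G_m$, or it is an abelian variety and lies in $J$.
The first case contradicts $\kappa\ne0$. The second is impossible
because the last coordinate of $u$ is not zero.
\end{proof}

\section{Poisson algebras for the missing label problems}
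\label{sec:Chains}

We identify $su(3)^*$ with the traceless Hermitian matrices $\xi$,
with the bracket
\[
\{f,g\}=i\tr\big(\xi\,[\nabla f,\nabla g]\big)
       =i\tr\big([\xi,\nabla f]\,\nabla g\big).
\]
The overall sign will play no role. In each chain, $c=(c_1,\dots,c_r)$
denotes the list of the Casimir functions of $G$ and of $H$. They
Poisson commute with all $H$-invariant functions.

\medskip\noindent
{\bf Chain i):} $G=SU(3)$, $H=SO(3)$.

Write $\xi=Q+K$, with $Q$ real symmetric and $Kv=iL\times v$,
$L\in\R^3$. Then $K^2=|L|^2-LL^T$. Put
\[
A=L\cdot QL,\qquad B=L\cdot Q^2L,\qquad \Delta=\det(L,QL,Q^2L).
\]
The Casimir functions are
\[
\tr\xi^2=\tr Q^2+2|L|^2,\qquad \tr\xi^3=\tr Q^3-3A,\qquad |L|^2 .
\]
The functions $c,A,B$ are algebraically independent, and the
$H$-invariant polynomials form a free module over $\C[c,A,B]$ with
basis $1,\Delta$ \cite{JMPW}.

Up to polynomials in $c$, we have $A=\frac13\tr Q^3$ and
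$B=-\tr(Q^2K^2)$. Therefore
\[
C=\{A,B\}=-i\tr\big([K,Q^2](QK^2+K^2Q)\big)
=-2i\,L^TQ^2KQL=2\Delta .
\]
The square $\Delta^2$ is the Gram determinant
$\det(L\cdot Q^{j+k}L)_{j,k=0}^2$. By the Cayley--Hamilton theorem it
belongs to $\Q[c,A,B]$. At $c=0$ we have $|L|^2=0$ and $Q^3=A$, so
\[
C^2\big|_{c=0}=4\det\begin{pmatrix}0&A&B\\A&B&0\\B&0&A^2\end{pmatrix}
=-4B^3-4A^4 .
\]

\medskip\noindent
{\bf Chain ii):} $G=SU(3)\times SU(3)$, $H$ the diagonal $SU(3)$.

A point of $\g^*$ is a pair $(\xi,\rho)$. The Casimir functions are
the traces of the squares and cubes of $\xi$, $\rho$ and $\xi+\rho$.
Put
\[
A=\tr(\xi^2\rho),\qquad B=\tr(\xi^2\rho^2),\qquad
W=\tr(\xi^2\rho^2\xi\rho)-\tr(\xi^2\rho\xi\rho^2).
\]
Again $c,A,B$ are algebraically independent, and the invariants form a
free module over $\C[c,A,B]$ with basis $1,W$ \cite{Teranishi,ADS}.
The bracket is a sum of two terms:
\[
C=\{A,B\}=i\tr\big([\xi^2,\rho](\xi\rho^2+\rho^2\xi)\big)
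+i\tr\big([\rho,\xi^2](\rho\xi^2+\xi^2\rho)\big)=-iW .
\]

Transposing both matrices fixes $c,A,B$ and changes the sign of $W$.
Hence $W^2\in\Q[c,A,B]$. At $c=0$ it is, by homogeneity, a combination
of $A^4$ and $B^3$. The coefficients are found from two complex points
with $c=0$, both having $\xi=E_{12}+E_{23}$:
\[
\begin{array}{ll}
\rho=E_{21}-E_{32}:& (A,B,W)=(0,-1,-2),\\
\rho=E_{31}-E_{23}:& (A,B,W)=(1,0,1).
\end{array}
\]
They give $C^2\big|_{c=0}=4B^3-A^4$.

\medskip
In both chains $C^2=2h(A,B;c)$, where $h$ has rational coefficients
and is homogeneous of degree $12$ on $\g^*$. Terms containing $c$ have
lower weight in $A,B$, so (\ref{eq:h}) holds for every value of $c$.
Taking the bracket of this relation with $A$ and with $B$ gives
(\ref{eq:alg}). We write $S_c$ for the corresponding surface.

An invariant $y=a+Cb$ which is not in $\C[c]$ is nonconstant on the
general $S_c$. It is therefore functionally independent of $c$.

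\section{The associative algebra of labelling operators}
\label{sec:Assoc}

Let $(G,H)$ be one of the two chains. A \emph{scalar} is an
$H$-invariant element $Y$ of the complex enveloping algebra $U(\g)$.
It is \emph{Hermitian} if it is fixed by the antilinear
anti-involution with $X^\dagger=-X$ for $X\in\g$. A Hermitian scalar
of order $D$ has a real invariant symbol $y$, homogeneous of degree
$D$. Here the generator with Hermitian matrix $T$ has the symbol
$\tr(\xi T)$.

Symmetrizing the functions $c_j$ gives Hermitian Casimir operators
$\hat c_j$ with rational eigenvalues. Put $\mathcal Z=\C[\hat c]$. The
elements of $\mathcal Z$ act as numbers on every multiplicity space.

We fix a basis of $\g$ with matrix entries in $\Q(i)$, and say that
$Y$ has \emph{algebraic coefficients} if its coefficients in this
basis lie in $\Qb$. Every finite dimensional representation contains a
lattice stable under a Chevalley basis. Hence for such $Y$ there is an
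integer $M>0$ such that all eigenvalues of $MY$, in all
representations, are algebraic integers. In particular,
\begin{equation}\label{eq:den}
\text{every rational eigenvalue of $Y$ lies in $M^{-1}\Z$.}
\end{equation}

Let $Y\notin\mathcal Z$ be a Hermitian scalar with algebraic
coefficients. Subtracting an element of $\Q[\hat c]$ does not affect
the rationality of the eigenvalues. So we may assume that
\begin{equation}\label{eq:min}
\text{the order $D$ of $Y$ cannot be lowered by subtracting an
element of $\Q[\hat c]$.}
\end{equation}
By repeatedly subtracting real polynomials in $\hat c$ we can write
\begin{equation}\label{eq:split}
Y=Z+Y',
\end{equation}
where $Z\in\mathcal Z$ and the Hermitian scalar $Y'$ have order at
most $D$, and the symbol of $Y'$ is not in $\C[c]$. If
$y\notin\C[c]$ we take $Z=0$.

We let $U(\g)$ act on $L^2(G)$ by left invariant differential
operators, and complete $Y'$ to a system of $n=\dim G$ commuting
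Hermitian operators $P_1,\dots,P_n$. Recall that the states of an
$SU(3)$ multiplet are labelled by three Gelfand--Tsetlin operators:
the hypercharge, the square of the isospin and its third component.
The system consists of:
\begin{itemize}
\item the Casimir operators $\hat c_j$ (three in chain i, six in
chain ii);
\item the internal labels of $H$ (the operator $L_3$ in chain i, three
Gelfand--Tsetlin operators in chain ii);
\item the Gelfand--Tsetlin operators of $G$, acting by right invariant
differential operators (three in chain i, six in chain ii);
\item the operator $P_n=Y'$.
\end{itemize}
This makes $8$ operators in chain i and $16$ in chain ii. With the
usual normalizations $P_1,\dots,P_{n-1}$ have rational eigenvalues
with bounded denominators. Their symbols Poisson commute with $A,B,C$.

Let $d_a$ be the order of $P_a$ and $p_a$ its symbol on
$T^*G=G\times\g^*$. The $p_a$ are functionally independent. Indeed,
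consider a linear relation between their differentials at a general
point. Varying the point of $G$ shows that the third group of symbols
does not occur in it, since the Gelfand--Tsetlin functions are
independent on a general coadjoint orbit. Moving the point of $\g^*$
along its $H$-orbit removes the second group in the same way. The
remaining symbols are independent by section \ref{sec:Chains}.

The Laplace operator $\Omega$ of $G$ is the sum of the quadratic
Casimir operators of its simple factors. We denote its symbol by
$|\xi|^2$. The map $p=(p_1,\dots,p_n)$ is therefore proper.

\section{Number Operators}\label{sec:Number}

Near a connected component of a regular fibre of $p$ there are
action--angle variables $(I,\theta)$, with
$\theta\in\R^n/2\pi\Z^n$. We take for the $I_j$ the integrals of the
canonical one-form over basic cycles, divided by $2\pi$. The $p_a$ are
real analytic functions of $I$. Since the actions are homogeneous of
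degree one in the momenta,
\[
\sum_jI_j\,\frac{\partial p_a}{\partial I_j}=d_a\,p_a .
\]

We use the Bohr--Sommerfeld rule to all orders
\cite{CdV,Charbonnel,VuNgoc}, applied to the commuting self-adjoint
operators $\hbar^{d_a}P_a$. \emph{For every sufficiently small closed
ball $\mathcal B$ of actions around a regular torus, there are real
smooth functions
\[
\varphi_a(I;\hbar)\sim p_a(I)+\hbar\,\varphi_{a,1}(I)
+\hbar^2\varphi_{a,2}(I)+\cdots,
\]
the expansions holding with all derivatives, with the following
property. For each $k\in\Z^n$ with $\hbar k\in\mathcal B$ there is a
unit vector $u_k\in L^2(G)$, microlocalized on the tori over
$\mathcal B$, such that
\begin{equation}\label{eq:BS}
\big(\hbar^{d_a}P_a-\varphi_a(\hbar k;\hbar)\big)u_k=O(\hbar^\infty),
\qquad a=1,\dots,n,
\end{equation}
uniformly in $k$.}

The integers $k_j$ are the eigenvalues of the number operators, and
(\ref{eq:BS}) resembles the relation $A=A(\mathcal N)$ of \cite{Das}.
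The vectors $u_k$ are orthonormal up to $O(\hbar^\infty)$. For one
ball this holds because distinct $k$ give values of $\varphi$ at
distance at least a constant times $\hbar$. For disjoint families of
tori it holds because the microsupports are disjoint.

The next lemma turns rational eigenvalues into polynomial dependence
on $k$. Its method, finite differences along combinatorial cubes,
comes from Hilbert's proof of his irreducibility theorem
\cite{Hilbert}; the density form of the cube argument is Szemer\'edi's.

\begin{lemma}\label{lem:diff}
Let $f$ be real analytic near a closed ball $\mathcal B\subset\R^n$,
with $\sum_jI_j\partial_jf=Df$ for an integer $D\ge1$. Let $N$ run
through a sequence tending to infinity, and let $f_N\to f$ in
$C^D(\mathcal B)$. Suppose that there are $\delta>0$ and sets
$\mathcal K_N\subset\Z^n\cap N\mathcal B$, with at least $\delta N^n$
elements, such that
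\[
\max_{k\in\mathcal K_N}\operatorname{dist}\big(N^Df_N(k/N),\Z\big)\to0 .
\]
Then $f$ is a polynomial with rational coefficients.
\end{lemma}

\begin{proof}
Fix a coordinate vector $e$ and an integer $s_0$. For large $N$ the
translates $\mathcal K_N-se$, $0\le s\le s_0$, lie in a box with at
most $C_0N^n$ lattice points, where $C_0$ depends only on
$\mathcal B$. Choose $s_0$ with $(s_0+1)\delta\ge2C_0$. By inclusion
and exclusion, two of the translates have at least $C_0N^n/(s_0+1)^2$
common points. So, for some $1\le s\le s_0$, a positive proportion of
the $k$ satisfy $k\in\mathcal K_N$ and $k+se\in\mathcal K_N$.

Apply this step successively to coordinate vectors
$e_{j_1},\dots,e_{j_D}$, which may be repeated, and pass to a
subsequence. We obtain fixed positive integers $s_1,\dots,s_D$, and at
least $\delta'N^n$ points $k$, $\delta'>0$, for which all the points
\[
k+\sum_{l=1}^D\epsilon_ls_le_{j_l},\qquad\epsilon_l\in\{0,1\},
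\]
lie in $\mathcal K_N$. The alternating sum of $N^Df_N(\cdot/N)$ over
these points equals $\psi(k/N)+o(1)$, where
\[
\psi=s_1\cdots s_D\,\partial_{j_1}\cdots\partial_{j_D}f .
\]
Hence $\operatorname{dist}(\psi(k/N),\Z)\to0$ uniformly for these $k$.

If the analytic function $\psi$ were not an integer constant, the set
$\{\psi\in\Z\}\cap\mathcal B$ would be compact and of measure zero.
Only $o(N^n)$ points $k/N$ could then approach it. So every derivative
of order $D$ of $f$ is a rational constant, and Euler's relation gives
the result.
\end{proof}

Put $\hbar=1/N$. Let $\mathcal H_N$ be the subspace of $L^2(G)$ on
which $\Omega\le N^2$. Let $\mathcal R_N\subset\mathcal H_N$ be the
span of the eigenvectors of $Y$ with rational eigenvalue. By Weyl's
law,
\[
\dim\mathcal H_N\sim(N/2\pi)^n\operatorname{vol}\{|\xi|<1\}.
\]

\begin{lemma}\label{lem:poly}
If $\dim\mathcal R_N/\dim\mathcal H_N$ does not tend to zero, then on
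some ball of actions $y$ and $p_1,\dots,p_{n-1}$ are polynomials in
$I$ with rational coefficients.
\end{lemma}

\begin{proof}
Suppose that $\dim\mathcal R_N\ge3\delta N^n$ along a sequence, with
$\delta>0$. The critical values of $p$ form a closed null set, and $p$
is a submersion almost everywhere. So the regular fibres fill almost
all of $T^*G$. Choose finitely many disjoint families of tori inside
$\{|\xi|<1\}$, over closed balls for which (\ref{eq:BS}) holds, which
cover this region up to a small volume. A family over $\mathcal B$ has
volume $(2\pi)^n|\mathcal B|$ and carries $|\mathcal B|N^n+o(N^n)$
vectors $u_k$. We can thus arrange that the total number of vectors
$u_k$ is at least $\dim\mathcal H_N-\delta N^n$ for large $N$.

Let $d=\max(D,d_1,\dots,d_n)$. Call $k$ \emph{good} if there is a
joint eigenvector in $\mathcal R_N$ for which the eigenvalues of the
$\hbar^{d_a}P_a$ are all within $\hbar^{d+1}$ of the numbers
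$\varphi_a(\hbar k;\hbar)$.

If $k$ is not good, (\ref{eq:BS}) shows that the projection of $u_k$
on $\mathcal R_N$ is $O(\hbar^\infty)$. The same holds for its
projection on $\mathcal H_N^\perp$, because the tori lie strictly
inside $\{|\xi|<1\}$. There are $O(N^n)$ such vectors, and they are
orthonormal up to $O(\hbar^\infty)$. Hence their projections on
$\mathcal H_N\ominus\mathcal R_N$ are linearly independent, and their
number is at most $\dim\mathcal H_N-\dim\mathcal R_N$. It follows that
at least $2\delta N^n$ indices are good. Along a subsequence, one
fixed ball contains a positive proportion of them.

Enlarge $M$ so that the eigenvalues of $P_1,\dots,P_{n-1}$ also lie in
$M^{-1}\Z$. For good $k$ and $a<n$, the number
$MN^{d_a}\varphi_a(k/N;1/N)$ is within $O(1/N)$ of an integer. Lemma
\ref{lem:diff} therefore applies to $Mp_a$.

By (\ref{eq:split}), $\hbar^DY$ is a polynomial in $\hbar$ and the
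operators $\hbar^{d_a}P_a$. Substituting the $\varphi_a$ in this
polynomial gives a function $\varphi_Y(I;\hbar)$ with leading term
$y$. By (\ref{eq:den}), $MN^D\varphi_Y(k/N;1/N)$ is within $O(1/N)$ of
an integer for good $k$. So Lemma \ref{lem:diff} applies to $My$ as
well.
\end{proof}

\section{Eigenvalues in the finite dimensional representations}
\label{sec:Rep}

We now compare Lemma \ref{lem:poly} with Lemma \ref{lem:period}.

\begin{theorem}\label{thm:density}
In chain i or chain ii, let $Y\notin\mathcal Z$ be a Hermitian scalar
with algebraic coefficients. Then the rational eigenvalues of $Y$,
counted in the regular representation, have density zero:
\[
\lim_{N\to\infty}\frac{\dim\mathcal R_N}{\dim\mathcal H_N}=0 .
\]
\end{theorem}

\begin{proof}
We may assume (\ref{eq:min}). Suppose that the conclusion fails, and
take the ball $\mathcal B$ given by Lemma \ref{lem:poly}. There are
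two cases.

\medskip\noindent
{\bf Case 1:} $y=\sigma(c)$ for a polynomial $\sigma$.

The $c_j(I)$ are algebraically independent elements of $\Q[I]$, so
their monomials are linearly independent over $\R$. Since
$\sigma(c(I))\in\Q[I]$, the coefficients of $\sigma$ are rational.
Then $Y-\sigma(\hat c)$ has lower order than $Y$, contrary to
(\ref{eq:min}).

\medskip\noindent
{\bf Case 2:} $y\notin\C[c]$.

Now $P_n=Y$, and $I\mapsto p(I)$ is a polynomial map over $\Q$ with
nonvanishing Jacobian on $\mathcal B$. Its image contains an open box.
Choose rational values in this box for $p_1,\dots,p_{n-1}$. This fixes
a rational $c$, and $y$ is nonconstant on $S_c$. Next choose a
rational value $E$ of $p_n=y$ in the box which is not exceptional for
$y$ on $S_c$. A corresponding point $I\in\mathcal B$ is a
nondegenerate solution of polynomial equations over $\Q$, so it has
algebraic coordinates.

The frequency vectors $\nabla p_1(I),\dots,\nabla p_n(I)$ form a basis
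of $\R^n$ with algebraic entries. Hence some coordinate vector $e$ has
an expansion
\[
e=\sum_{a=1}^nt_a\nabla p_a(I),\qquad t_a\in\Qb\cap\R,\qquad t_n\ne0 .
\]
On the torus over $I$, the flow of $\sum_at_ap_a$ is
$\theta\mapsto\theta+\tau e$. It closes at $\tau=2\pi$.

Map this closed trajectory to $S_c$ by the functions $(A,B,C)$. The
image is a closed path $\gamma$ in $\Gamma_E$. Since
$p_1,\dots,p_{n-1}$ commute with $A,B,C$, the path is a trajectory of
the Hamiltonian $t_ny$. Therefore
\[
\oint_\gamma\eta=\pm2\pi\,t_n .
\]
This is a nonzero algebraic multiple of $\pi$, contrary to Lemma
\ref{lem:period}.
\end{proof}

To answer Racah's question, no assumption on the coefficients is
needed.

\begin{theorem}\label{thm:racah}
In chain i or chain ii, let $Y$ be a Hermitian scalar whose
eigenvalues in all irreducible representations of $G$ are rational.
Then $Y$ is a polynomial in the Casimir operators of $G$ and $H$.
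\end{theorem}

\begin{proof}
Suppose that $Y\notin\mathcal Z$, and let $D$ be its order. The
Hermitian scalars of order at most $D$ form a finite dimensional real
space. The symmetrized invariants with rational coefficients give it a
rational structure, for which its intersection with $\mathcal Z$ is a
rational subspace.

Consider the elements $\tilde Y$ of this space, outside $\mathcal Z$,
which have the same characteristic polynomial as $Y$ in every
irreducible representation. These conditions are polynomial equations
over $\Q$, because the characteristic polynomials of $Y$ are rational.
By Hilbert's basis theorem finitely many of them suffice. We obtain a
nonempty real semialgebraic set defined over $\Q$. By the
Tarski--Seidenberg theorem it has a point with algebraic coordinates.
All eigenvalues of this $\tilde Y$ are rational, which contradicts
Theorem \ref{thm:density}.
\end{proof}

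\section{Labelling operators for groups of higher rank}
\label{sec:Higher}

In this section $G$ is compact, semisimple and simply connected, and
$H$ is a closed connected subgroup. Several labels may now be missing.
We reduce the problem to Theorem \ref{thm:racah} by means of the
Harish-Chandra projection.

Suppose that there is $z\in\h$ whose centralizers have the form
\begin{equation}\label{eq:levi}
\g^z=\g_0\oplus\mathfrak a,\qquad \h^z=\h_0\oplus\mathfrak a',
\qquad \mathfrak a'\subset\mathfrak a .
\end{equation}
Here $\mathfrak a$ is the centre of $\g^z$, and $\g_0\supset\h_0$ is
isomorphic to the pair of Lie algebras of chain i or chain ii.

\begin{theorem}\label{thm:higher}
Under assumption (\ref{eq:levi}), there is a multiplicity space of
dimension at least two on which every Hermitian $H$-invariant
$Y\in U(\g)$ with rational spectrum acts as a number. Consequently no
family of such operators resolves the multiplicities of $G\supset H$.
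\end{theorem}

\begin{proof}
Decompose $\g_\C=\mathfrak n_-\oplus\g^z_\C\oplus\mathfrak n_+$
according to the sign of the eigenvalues of $-i\operatorname{ad}z$.
Let $\Pi$ be the projection of $U(\g)$ on $U(\g^z)$ along
$\mathfrak n_-U(\g)+U(\g)\mathfrak n_+$. It commutes with $\dagger$
and with the action of $\h^z$. Since $Y$ commutes with $z$, we have
$Y-\Pi(Y)\in U(\g)\mathfrak n_+$.

In an irreducible representation $V$ of $G$, the subspace $V^+$
annihilated by $\mathfrak n_+$ is an irreducible $\g^z$-module. It
consists of an irreducible $\g_0$-module $V_0$, on which $\mathfrak a$
acts by a character $\zeta$. The operator $Y$ acts on $V^+$ as the
element $Y_\zeta\in U(\g_0)$ obtained by evaluating $\Pi(Y)$ at
$\zeta$. For every unitary character $\zeta$, the element $Y_\zeta$ is
a Hermitian scalar of the chain $\g_0\supset\h_0$. It depends
polynomially on $\zeta$.

Choose simple roots for which $-iz$ is dominant, and fix $V_0$. The
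Dynkin labels $\ell=(\ell_1,\dots,\ell_s)$ of $V$ at the simple roots
outside $\g_0$ are arbitrary nonnegative integers. The map
$\ell\mapsto\zeta$ extends to an affine bijection from $\Q^s$ onto the
rational characters of $\mathfrak a$, that is, the restrictions of
rational combinations of weights.

The characteristic polynomial of $Y_{\zeta(\ell)}$ on $V_0$ is
polynomial in $\ell$, and has only rational roots when all $\ell_j$
are nonnegative integers. So its coefficients lie in $\Q[\ell]$. By
Hilbert's irreducibility theorem \cite{Hilbert} it splits into linear
factors over $\Q[\ell]$. Thus $Y_\zeta$ has rational eigenvalues on
$V_0$ for every rational $\zeta$. Since $V_0$ was arbitrary, Theorem
\ref{thm:racah} shows that $Y_\zeta$ is a polynomial in the Casimir
operators of $\g_0$ and $\h_0$.

Finally choose $V$ such that $V_0$ contains some $\h_0$-module twice.
One may take $L=2$ in the representation $(2,2)$ for chain i, and the
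octet in the product of two octets for chain ii. The corresponding
highest vectors are annihilated by $\mathfrak n_+$, so they are
highest vectors of $H$ with a common weight. Every $H$-highest vector
of that weight has the top eigenvalue of $-iz$, and so lies in $V^+$.
Hence $Y$ acts as a number on this multiplicity space.
\end{proof}

\subsection{The Clebsch--Gordan problem}

Let $G=G_1\times G_1$ with $G_1$ simple, and let $H$ be the diagonal.
Suppose that two simple roots of $G_1$ are joined by a single bond.
Choose $z$ with $-iz$ dominant and annihilated by exactly these two
simple roots. Then (\ref{eq:levi}) holds with chain ii.

Such a bond exists in every type except $A_1$, $B_2$ and $G_2$.
Therefore the multiplicities in tensor products cannot be resolved by
Hermitian scalars with rational spectra for $SU(q)$ with $q\ge3$, for
$Spin(q)$ with $q\ge6$, for the symplectic groups of rank at least
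three, or for $F_4$, $E_6$, $E_7$ and $E_8$.

\subsection{The chains $SU(q)\supset SO(q)$ and $SU(2q)\supset Sp(q)$}

For odd $q\ge3$, take $z\in so(q)$ with the eigenvalue $0$ of
multiplicity three and all other eigenvalues simple. Then
(\ref{eq:levi}) holds with chain i.

For even $q\ge6$, take $z\in so(q)$ with the eigenvalues $i$ and $-i$
of multiplicity three and all other eigenvalues simple. Then
$\g_0=su(3)\oplus su(3)$, and $\h_0=su(3)$ is embedded by
$X\mapsto(X,\bar X)$. After an automorphism of the second summand this
is chain ii. The same choice of eigenvalues works for the compact
symplectic group $Sp(q)\subset SU(2q)$, $q\ge3$. Theorem
\ref{thm:higher} applies in all these cases.

\section{Discussion}\label{sec:Discussion}

The difference between the solvable algebras and the missing label
algebras is visible in the Casimir relation. In the algebras of
\cite{Das}, the function $h$ is at most quadratic in $B$. The level
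curves of $A$ are conics, and the time form $dB/C$ has poles at
infinity. Its periods are $2\pi i$ times algebraic residues, in
agreement with the polynomial formulae for $A(\mathcal N)$.

The term $B^3$ in (\ref{eq:h}), together with $A^4$, removes these
poles for every polynomial Hamiltonian at once. Thus the irrational
eigenvalues found in \cite{BM,JMPW} are not caused by an unfortunate
choice of operator.

Our theorems concern Hermitian elements of the enveloping algebra.
They do not apply to nonorthogonal bases such as Elliott's
\cite{Elliott}, or to orthonormal bases defined by other means. The
following problems remain open here.
\begin{itemize}
\item Does Theorem \ref{thm:racah} hold without hermiticity? That
assumption was needed to pass from the approximate eigenvectors
(\ref{eq:BS}) to true eigenvalues.
\item The chain $SU(4)\supset SO(4)$ and the tensor products for
$B_2$ and $G_2$ do not satisfy (\ref{eq:levi}), and need a separate
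treatment.
\item Theorem \ref{thm:density} says that almost no eigenvalue has
degree one over $\Q$. It is natural to ask whether the degrees of the
eigenvalues are unbounded, and what their Galois groups are.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Elliott} J. P. Elliott, Proc. Roy. Soc. London A {\bf 245},
128 and 562 (1958).

\bibitem{BM} V. Bargmann and M. Moshinsky, Nucl. Phys. {\bf 23}, 177
(1961).

\bibitem{JMPW} B. R. Judd, W. Miller, J. Patera and P. Winternitz,
\emph{Complete sets of commuting operators and $O(3)$ scalars in the
enveloping algebra of $SU(3)$}, J. Math. Phys. {\bf 15}, 1787 (1974).

\bibitem{Racah} G. Racah, \emph{Lectures on Lie groups}, in Group
Theoretical Concepts and Methods in Elementary Particle Physics
(Istanbul, 1962), ed. F. G\"ursey, Gordon and Breach (1964).

\bibitem{MPSW} M. Moshinsky, J. Patera, R. T. Sharp and P. Winternitz,
\emph{Everything you always wanted to know about $SU(3)\supset O(3)$},
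Ann. Phys. {\bf 95}, 139 (1975).

\bibitem{CLMZ} R. Campoamor-Stursberg, D. Latini, I. Marquette and
Y.-Z. Zhang, \emph{Polynomial algebras from Lie algebra reduction
chains $\g\supset\g'$}, Ann. Phys. {\bf 459} (2023).

\bibitem{CPV1} N. Cramp\'e, L. Poulain d'Andecy and L. Vinet,
\emph{A Calabi--Yau algebra with $E_6$ symmetry and the
Clebsch--Gordan series of $sl_3$}, J. Lie Theory {\bf 31}, 1085
(2021).

\bibitem{CPV2} N. Cramp\'e, L. Poulain d'Andecy and L. Vinet,
\emph{The missing label of $su_3$ and its symmetry}, Commun. Math.
Phys. {\bf 400}, 179 (2023).

\bibitem{Das} C. Daskaloyannis, \emph{Quadratic Poisson algebras of
two-dimensional classical superintegrable systems and quadratic
associative algebras of quantum superintegrable systems}, J. Math.
Phys. {\bf 42}, 1100 (2001).

\bibitem{Gavrilov} L. Gavrilov, \emph{Isochronicity of plane
polynomial Hamiltonian systems}, Nonlinearity {\bf 10}, 433 (1997).

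\bibitem{Wust} G. W\"ustholz, \emph{Algebraische Punkte auf
analytischen Untergruppen algebraischer Gruppen}, Ann. of Math.
{\bf 129}, 501 (1989).

\bibitem{HW} A. Huber and G. W\"ustholz, \emph{Transcendence and
Linear Relations of 1-Periods}, Cambridge University Press (2022).

\bibitem{Teranishi} Y. Teranishi, \emph{The ring of invariants of
matrices}, Nagoya Math. J. {\bf 104}, 149 (1986).

\bibitem{ADS} H. Aslaksen, V. Drensky and L. Sadikova, \emph{Defining
relations of invariants of two $3\times3$ matrices}, J. Algebra
{\bf 298}, 41 (2006).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Spectre conjoint
d'op\'erateurs pseudo-diff\'erentiels qui commutent II. Le cas
int\'egrable}, Math. Z. {\bf 171}, 51 (1980).

\bibitem{Charbonnel} A.-M. Charbonnel, \emph{Comportement
semi-classique du spectre conjoint d'op\'erateurs
pseudodiff\'erentiels qui commutent}, Asymptotic Anal. {\bf 1}, 227
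(1988).

\bibitem{VuNgoc} S. V\~u Ng\d{o}c, \emph{Syst\`emes int\'egrables
semi-classiques: du local au global}, Panoramas et Synth\`eses
{\bf 22}, Soc. Math. France (2006).

\bibitem{Hilbert} D. Hilbert, J. Reine Angew. Math. {\bf 110}, 104
(1892).

\end{thebibliography}

\end{document}
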